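\documentclass[12pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{property}[theorem]{Property}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\title{Latin cubes with forbidden entries:\\ the exact threshold and a parity criterion above it}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent
{\bf Abstract.}
Let $A$ be an $n\times n\times n$ array with at most $m$ forbidden symbols in each cell, in which no symbol is forbidden more than $m$ times along a line. For all large $n$, we prove that every such array is avoided by some Latin cube if and only if $m\le n/8$. We also determine what happens beyond this threshold: for $m\le(1/6-\varepsilon)n$, the array is avoidable if and only if the defining linear equations can be solved modulo $2$. Both results extend to Latin hypercubes of every dimension $d\ge 3$, with $1/8$ and $1/6$ replaced by $2^{-d}$ and $\frac43\cdot 2^{-d}$.

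\section{Introduction}

Suppose that each cell of a $d$-dimensional array of order $n$ holds a set of forbidden symbols from $[n]=\{1,\dots,n\}$. Treating the symbol as an extra coordinate, we regard the array as a set $A\subseteq[n]^{d+1}$. It is an {\em $m$-array} if it meets every axis-parallel line at most $m$ times, and a {\em Latin hypercube} if it meets every such line exactly once. The {\em conflicts} of a Latin hypercube $L$ are the elements of $L\cap A$, and $A$ is {\em avoidable} if some $L$ has none. For $d=2$ and $d=3$, the $m$-arrays are known as $(m,m,m)$-arrays and $(m,m,m,m)$-cubes.

H\"aggkvist \cite{Hag} conjectured that, for some $\gamma>0$, all $(m,m,m)$-arrays with $m\le\gamma n$ are avoidable. This was settled in \cite{And,ACO}. Casselgren, Markstr\"om and Pham \cite{CMP} proved the corresponding statement for cubes of order $2^t$, $t\geq 30$, with $\gamma=2^{-25}$. Casselgren and Pham \cite{CP} treated all large even orders, again with a small constant, and conjectured that the statement holds for every order. An example from \cite{CO} shows that $\gamma\le1/3$. The survey \cite{BDKOW} records both odd orders and higher dimensions as open.

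We determine the exact range of $m$, and characterize the avoidable arrays in a larger range. Call $T\subseteq[n]^{d+1}$ {\em even} if it has an even number of elements in every $2\times\dots\times2$ subbox. The parity of $|L\cap T|$ is then the same for all Latin hypercubes $L$ (Property \ref{p:line}). If it is odd, we call $T$ a {\em parity obstruction}. An array containing a parity obstruction is clearly unavoidable. Put
$$\gamma_2=\tfrac3{10}\qquad\text{and}\qquad \gamma_d=\tfrac43\cdot2^{-d}\quad(d\ge3).$$

\begin{theorem}\label{main}
Let $d\ge2$ and $0<\gamma<\gamma_d$. The following hold in dimension $d$ for all sufficiently large orders $n$.
\begin{itemize}
\item[(a)] Every $m$-array is avoidable if and only if $m\le n/2^d$.
\item[(b)] If $m\le\gamma n$, then an $m$-array is avoidable if and only if it contains no parity obstruction. In either case, some Latin hypercube has at most one conflict with it.
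\end{itemize}
\end{theorem}

For cubes, the threshold is thus exactly $n/8$, and parity is the only obstacle up to $(1/6-\varepsilon)n$. By linear algebra, $A$ contains no parity obstruction precisely when some $\F_2$-valued function vanishing on $A$ has all line sums equal to $1$. So avoidability can be decided in polynomial time in the range of (b).

Part (a) implies the conjecture of Casselgren and Pham, since the finitely many small orders are covered by decreasing the constant. It also answers, for large $n$, Problem 1.2 of \cite{CMP}, which asks for the least $m$ admitting an unavoidable $(m,m,m,m)$-cube all of whose square layers are avoidable. By the cases $d=3$ and $d=2$, the answer is $\lfloor n/8\rfloor+1$.

We do not obtain an explicit lower bound on $n$, and we do not know whether $\gamma_d$ is optimal. Property \ref{p:limit} shows that it cannot be raised above $\frac32\cdot2^{-d}$.

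\begin{problem}
For cubes, does (a) hold for every $n$? Does (b) hold for every $\gamma<3/16$?
\end{problem}

Our extremal arrays are built by adding labels in $\F_2^d$. Wagner and Wild \cite{WW} used such sums to bound the coboundary expansion of complete multipartite complexes, and Lee \cite{Lee} found a parity obstruction at codegree about $3n/4$ for Steiner triple systems. The existence proof follows the absorption scheme of Delcourt and Postle \cite{DP} and Keevash \cite{Kee}. We borrow fake edges from the former, and integral absorbers, splitting and elimination from the latter. The work lies in carrying this out in the partite setting, at densities where some of the local exchanges that the scheme needs do not exist.

Section 2 contains the algebraic facts and the examples. Theorem \ref{main} is proved in Section 3.

\section{Definitions and properties of line functions}

Throughout, $k=d+1$. A {\em box} of dimension $d\ge0$ is a product $X=V_1\times\dots\times V_k$ of disjoint nonempty finite sets, called {\em parts}, whose elements are {\em vertices}. A {\em face} is a set of vertices with at most one in each part. Faces of size $k$, $d$ and $d-1$ are {\em points}, {\em lines} and {\em planes}, respectively. A face $\tau$ lies {\em on} a face $\sigma$ if $\sigma\subseteq\tau$, and it lies {\em inside} a vertex set $Z$ if $\tau\subseteq Z$. We write $\sigma+v$ for $\sigma\cup\{v\}$. A set of points is {\em $\gamma$-bounded} if it contains at most a proportion $\gamma$ of the points on each line.

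We identify sets with their indicator vectors. For a point $x$, let $\partial x$ be the sum of the $k$ lines on which $x$ lies, and extend $\partial$ linearly. A set $P$ of points is a {\em matching} if $\partial P$ has entries in $\{0,1\}$; it {\em covers} the lines in $\partial P$. Thus $L$ is a Latin hypercube if and only if $\partial L=\one$.

\begin{definition}
A vector $J$ indexed by lines is {\em divisible} if $J=\partial\Phi$ for an integer vector $\Phi$.
\end{definition}

The parts missed by a face $\rho$ with $|\rho|\le d$ form a box of dimension $d-|\rho|$. The {\em link} at $\rho$ of a vector $J$ on lines or on points is the vector $J_\rho(\sigma)=J(\rho\cup\sigma)$ in this box. Conversely, $\rho*\Phi$ is obtained by adjoining $\rho$ to every term of $\Phi$. A map $\psi$ sending each part to itself acts on faces, and linearly on vectors.

\begin{property}\label{p:div}
Let $J$ be divisible. Then its links and $\psi J$ are divisible, and $J$ is divisible in any subbox containing its support. If $d\geq 1$, $\psi$ moves only vertices of $V_i$, and $J_v=\partial\Phi^v$ for all $v\in V_i$, then
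\begin{equation}\label{contract}
J-\psi J=\partial\sum_{v\in V_i}\big(v*\Phi^v-\psi(v)*\Phi^v\big).
\end{equation}
\end{property}
\begin{proof}
Taking links and applying $\psi$ both commute with $\partial$. For a subbox, let $\psi$ be a retraction onto it. Equation \eqref{contract} follows from $\partial(v*\Phi)=\Phi+v*\partial\Phi$.
\end{proof}

For points $x,y$ and $S\subseteq[k]$, let $x^S$ agree with $y$ in the parts indexed by $S$ and with $x$ elsewhere. Put
$$[x,y]=\sum_{S\subseteq[k]}(-1)^{|S|}x^S.$$
This is zero if $x$ and $y$ share a vertex. Otherwise its positive and negative terms are the two Latin hypercubes of order $2$ inside $x\cup y$. In both cases $\partial[x,y]=0$.

\begin{definition}
A map $f$ from $X$ to an abelian group is a {\em line function} if $f(x)=\sum_{\ell\subseteq x}g(\ell)$ for some map $g$ on lines. Equivalently, $f=g_1+\dots+g_k$, where $g_i$ does not depend on the $i$th coordinate.
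\end{definition}

In dimension $0$ the line functions are the constants. If $d\ge1$ and $v,w$ belong to the same part, then the difference of the {\em layers} $f_v$ and $f_w$ is a line function in dimension $d-1$. If $f$ has $\gamma$-bounded support, then this difference has $2\gamma$-bounded support.

\begin{property}\label{p:line}
A set $T$ is even if and only if its indicator is a line function over $\F_2$. In that case the parity of $|L\cap T|$ does not depend on the Latin hypercube $L$.
\end{property}
\begin{proof}
A line function, extended linearly, vanishes on every $[x,y]$. Conversely, suppose that $f$ vanishes on every $[x,y]$, and fix $y$. Then $f(x)=-\sum_{S\ne\emptyset}(-1)^{|S|}f(x^S)$, and each term is independent of some coordinate of $x$. Finally, $\sum_{x\in L}f(x)=\sum_\ell g(\ell)$.
\end{proof}

\begin{property}\label{p:min}
Let $f$ be a nonzero line function with $2^{-d}$-bounded support. Then the support contains a proportion exactly $2^{-d}$ of every line. Moreover, each part splits into $2^d$ classes of equal size such that the support is the blow-up of a Latin hypercube of order $2^d$ on the classes.
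\end{property}
\begin{proof}
This is trivial for $d=0$, so let $d\ge1$. Put $v$ and $w$ in the same class if $f_v=f_w$. Each part has at least two classes, since otherwise $f$ would be constant, and hence zero, on all lines in that direction. Let $v,w$ be in different classes. By induction, $f_v-f_w$ is nonzero on a proportion exactly $2^{1-d}$ of each line. Hence $f_v$ and $f_w$ have disjoint supports, each occupying a proportion exactly $2^{-d}$ of each line. This proves the first assertion. It also shows that the support meets each line in exactly one class, and that every class arises in this way. The second assertion follows.
\end{proof}

In particular, a line function with $\gamma$-bounded support is zero if $\gamma<2^{-d}$. The next property explains why only parity matters somewhat above this density.

\begin{property}\label{p:two}
Let $d\ge2$ and $\gamma<\frac43\cdot2^{-d}$. A line function $f$ with $\gamma$-bounded support takes its values in a subgroup of order at most $2$.
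\end{property}
\begin{proof}
Assume $f\ne0$. Fix $v_0\in V_k$ and put $D_v=f_v-f_{v_0}$ for $v\in V_k$. Since $f$ has a zero on every line, it suffices to show that all $D_v$ take values in one subgroup of order $2$.

We first show that the following situation is impossible:
\begin{equation}\label{prop}
D_v=a_vF\ \text{ for all $v$, with group elements $a_v$ and one $\{0,\pm1\}$-valued function $F$.}
\end{equation}
If $F(y)=0$, then $f_v(y)$ does not depend on $v$, and so is zero. If $F(y)\ne0$, then $f_v(y)=0$ for more than half of the $v$, and hence exactly when $a_v$ takes its majority value. So some layer $f_w$ is zero. But then every $f_v=f_v-f_w$ is a line function with $\gamma$-bounded support. As $\gamma<2^{1-d}$, this gives $f=0$.

Let $d=2$, so that $\gamma<1/3$. A nonzero difference of layers has the form $\alpha(x_1)-\beta(x_2)$ and vanishes on more than a third of each line. Hence $\alpha$ and $\beta$ take the same two values, each on more than a third of the respective part. Fixing $o\in V_1$, we may therefore write each nonzero $D_v$ as $\alpha_v-\beta_v$, with $\alpha_v=a_v1_{S_v}$, $\beta_v=a_v1_{T_v}$ and $o\notin S_v$. Let $D_v$ and $D_w$ be nonzero, and note that $D_v-D_w$ is also a difference of layers.

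If $S_v=S_w$, then $\beta_v-\beta_w$ takes its values in $\{0,a_v-a_w\}$. This set contains neither $a_v$ nor $-a_w$, so $T_v=T_w$.

Suppose $S_v\ne S_w$. Then $\alpha_v-\alpha_w$ takes exactly two values, one of which is $0$. As $a_v-a_w\notin\{a_v,-a_w\}$, the other value is taken exactly on $S_v\triangle S_w$. So each of $S_v$, $S_w$, $S_v\triangle S_w$ and their complements contains more than a third of $V_1$. If one of $S_v\setminus S_w$, $S_w\setminus S_v$ and $S_v\cap S_w$ were empty, three of these six sets would partition $V_1$. Thus none is empty, and $a_v=a_w=-a_w$.

By \eqref{prop}, the sets $S_v$ do not all coincide. It follows that all $a_v$ equal a single element of order $2$.

Now let $d\ge3$. By induction, each nonzero $D_v$ equals $a_v1_{S_v}$ with $a_v$ of order $2$, and $D_v-D_w$ takes at most one nonzero value. If $a_v\ne a_w$, then $a_v$, $a_w$ and $a_v+a_w$ are distinct and nonzero, which forces $S_v=S_w$. So if the $a_v$ were not all equal, all the $S_v$ would coincide, contrary to \eqref{prop}.
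\end{proof}

\begin{property}\label{p:Q}
Let $A\subseteq X$ be $\gamma$-bounded, and let $Q=\partial\Z^X/\partial\Z^{X\setminus A}$. If $\gamma<2^{-d}$, then $Q=0$. If $d\ge2$ and $\gamma<\frac43\cdot2^{-d}$, then $|Q|\le2$.
\end{property}
\begin{proof}
The map $x\mapsto\partial x+\partial\Z^{X\setminus A}$ is a line function supported in $A$, and its values generate $Q$. Apply the last two properties.
\end{proof}

We turn to the examples.

\begin{property}\label{p:example}
For all $d\ge2$ and $n\ge1$, there is a parity obstruction which is an $m$-array with $m=\lfloor n/2^d\rfloor+1$.
\end{property}
\begin{proof}
Give each vertex $v$ a label $\phi(v)\in\F_2^d$, using each label at most $m$ times in each part. Write $\phi(x)=\sum_i\phi(x_i)$, and let $T=\{x:\phi(x)=0\}$. This is an $m$-array. Over $\F_2$,
$$1_T(x)=\prod_{j=1}^d\Big(1+\sum_{i=1}^k\phi(x_i)_j\Big).$$
Each term in the expansion involves at most $d$ coordinates of $x$, so $T$ is even.

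Start with labels distributed as evenly as possible, and fix a Latin hypercube $L$. If $n$ is odd, then $|L|$ is odd, so $\phi$ takes some value an odd number of times on $L$. Translating the labels in $V_1$ makes this value $0$.

Let $n$ be even, and put $\sigma_i=\sum_{v\in V_i}\phi(v)$. A term involving $r<d$ coordinates sums over $L$ to a multiple of $n^{d-r}$, which is even. The remaining terms give
$$|L\cap T|\equiv\sum_{i=1}^k\det(\sigma_1,\dots,\sigma_{i-1},\sigma_{i+1},\dots,\sigma_k)\pmod2 .$$
In each part the labelling is not constant, and some label is used fewer than $m$ times. By relabelling at most one vertex per part, we can therefore ensure $\sigma_i\ne0$. After applying an invertible linear map to the labels of each part, we may assume that $\sigma_1,\dots,\sigma_d$ is the standard basis and $\sigma_k=\sigma_1+\sigma_2$. Then exactly three of the determinants are nonzero.
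\end{proof}

\begin{property}\label{p:limit}
For $d\ge2$ and large $n$, there is an unavoidable $m$-array with $m=\frac32\cdot2^{-d}n+O(1)$ that contains no parity obstruction.
\end{property}
\begin{proof}
Append a bit to the labels above, splitting each label class evenly, and let $e\in\F_2^{d+1}$ be the new unit vector. Choose a subgroup $K$ of order $4$ containing $e$, and $o\in K\setminus\{0,e\}$. Let $A_0=\{x:\phi(x)\in K\setminus\{o\}\}$. The three sets $T_{ab}=\{x:\phi(x)\in\{a,b\}\}$, for distinct $a,b\in K\setminus\{o\}$, are even and sum to zero modulo $2$. Since $T_{0e}$ is a parity obstruction, exactly two of them are, say $T_{ab}$ and $T_{ac}$. Obtain $A$ from $A_0$ by deleting two points on a common line, with labels $b$ and $c$. A Latin hypercube avoiding $A$ would contain both, so $A$ is unavoidable.

It remains to show that $A_0$ has no nonempty even subset $T$ other than these three. By Property \ref{p:min} in dimension $d-1$, vertices of one part with equal labels have equal layers in $T$. We may thus identify each part with $\F_2^{d+1}$. By the same property, if $v+w\in K$, then $T_v\triangle T_w$ is either empty or all of $\{y:\phi(y)\in v+K\}$. Hence there are functions $t_i:V_i\to\F_2$ such that $1_T+\sum_it_i(x_i)$ is constant on each product of cosets of $K$ whose sum is $K$.

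As $1_T$ vanishes where $\phi(x)=o$, we get $t_i(v+u)+t_i(v)=t_j(w+u)+t_j(w)$ for all $u\in K$, $i\ne j$, $v\in V_i$ and $w\in V_j$. The common value $\lambda(u)$ is linear in $u$, and $1_T(x)=\lambda(\phi(x)+o)$ on $A_0$. This leaves only the empty set and the three sets above.
\end{proof}

Finally we need an inequality for real line functions. Let $\E$ denote the average over $X$, let $\E_i$ denote the average over the $i$th coordinate, and put $\|f\|=\E|f|$. Define $c_3=3.2$, $c_4=5.1$, and $c_k=10\cdot2^{k-5}-1$ for $k\ge5$. Note that
\begin{equation}\label{gc}
\gamma_dc_{d+1}<1\qquad\text{for all }d\ge2 .
\end{equation}
The proof applies an argument in the spirit of Garland \cite{Gar} to square roots, and then uses the usual cone recursion (cf.\ \cite{DK}).

\begin{property}\label{p:L1}
Let $k\ge3$. Every real line function can be written as $f=\sum_ig_i$, with $g_i$ independent of the $i$th coordinate and $\sum_i\|g_i\|\le c_k\|f\|$.
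\end{property}
\begin{proof}
First let $k\le5$, and put $\kappa=(\sqrt d-1)^2/2<1$. We claim that for real $s_1,\dots,s_k$,
\begin{equation}\label{pointwise}
\Big(\sum s_i\Big)^2\le\kappa\sum s_i^2+(k-\kappa)\Big|\sum s_i|s_i|\Big| .
\end{equation}
We may assume $\sum s_i\ge0$. Let $a$ and $b$ be the Euclidean norms of the positive and negative parts of $(s_i)$. If $b=0$, use Cauchy--Schwarz. Otherwise $\sum s_i\le\sqrt d\,a-b$. If $b\ge a$, the left side is at most $2\kappa a^2\le\kappa(a^2+b^2)$. For $b\le a$, the function
$$(\sqrt d\,a-b)^2-\kappa(a^2+b^2)-(k-\kappa)(a^2-b^2)$$
is convex in $b$, equals $-a^2$ at $b=0$, and vanishes at $b=a$. This proves \eqref{pointwise}.

Choose the representation of $f$ minimizing $\sum_i\E|g_i|^{3/2}$, and put $s_i=\operatorname{sign}(g_i)|g_i|^{1/2}$. Any function independent of coordinates $i$ and $j$ can be moved from $g_j$ to $g_i$, so minimality gives $\E_js_i=\E_is_j$ for $i\neq j$. Therefore $\E s_is_j=\E(\E_js_i)^2\ge0$. By \eqref{pointwise},
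$$\sum\|g_i\|=\sum\E s_i^2\le\E\Big(\sum s_i\Big)^2\le\kappa\sum\|g_i\|+(k-\kappa)\|f\|.$$
For $k=3,4,5$, the ratio $(k-\kappa)/(1-\kappa)$ is $3.18\ldots$, $5.09\ldots$ and $9$, as required.

For $k>5$, let $g_k=f_w$, where $w\in V_k$ minimizes $\|f_w\|$, and represent each $f_v-f_w$ by induction. The total norm is at most $(1+2c_{k-1})\|f\|=c_k\|f\|$.
\end{proof}

\section{Proof of the main theorem}

The plan is to reserve a sparse set $R$ of lines, and to build an absorber which can be covered together with any divisible subset of $R$. Almost all other lines are covered by rounding a fractional Latin hypercube, and the rest with the help of $R$. All parity defects in the absorber are passed along a chain to a single point.

Fix $d\ge2$ and constants $0<\gamma<\gamma'<\gamma_d$. Let $X$ have parts of size $n$, where $n$ is large, and let $A\subseteq X$ be $\gamma$-bounded. Points outside $A$ are {\em allowed}. Constants never depend on $n$ or $A$. The letter $\Lambda$ denotes a quantity $\exp(O(\sqrt{\log n}))$, which may change between occurrences.

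A family of vertex sets, possibly with repetitions, is {\em $\theta$-sparse} if each face $\rho$ with $|\rho|<d$ is inside at most $\theta n^{d-|\rho|}$ members. It is {\em sparse} if it is $n^{-\eta}$-sparse for a constant $\eta>0$. A set of lines or points with at most $\theta n$ members on each plane is $O(\theta)$-sparse. So is the set of lines inside the members of a $\theta$-sparse family of sets of bounded size.

A {\em set of sequences} will mean a subset of some product $V_{i_1}\times\dots\times V_{i_h}$, and its {\em density} is taken in that product. We use the same letter for a sequence and for its set of entries.

We begin with the fractional problem.

\begin{lemma}\label{l:frac}
Let $U$ be a sparse divisible set of lines. There is a function $w:X\to[0,3/n]$ that vanishes on $A$ and satisfies $\partial w=\one-U$.
\end{lemma}
\begin{proof}
Let $H$ be the set of allowed points on no line of $U$. Suppose that no such $w$ is supported in $H$. By separation, there is a real function $g$ on lines whose line function $f=\partial^*g$ satisfies
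\begin{equation}\label{sep}
n^{-d}\langle g,\one-U\rangle<-3\|f^-1_H\|,
\end{equation}
where $\partial^*$ is the transpose of $\partial$ and $f^-=\max(-f,0)$. Neither side changes if we alter $g$ on $U$. Since $\one-U$ is divisible, neither side changes if we add an element of $\ker\partial^*$ to $g$. Use these operations to minimize $\sum_\ell|g(\ell)|$, and let $g_i$ be the restriction of $g$ to the lines missing $V_i$. Then $g$ vanishes on $U$, so the left side of \eqref{sep} is $\E f$. Also $\sum\|g_i\|\le c_k\|f\|$, by Property \ref{p:L1}.

Let $N=\{x\in A:f(x)<0\}$. As $0\le\E_i1_N\le\gamma$,
$$\|f^-1_A\|=-\sum_i\E\Big[g_i\Big(\E_i1_N-\frac\gamma2\Big)\Big]-\frac\gamma2\E f\le\frac\gamma2\big(c_k\|f\|-\E f\big).$$
On a line outside $U$, only $o(n)$ points lie on lines of $U$. Hence all points on lines of $U$ together contribute at most $o(1)\sum\|g_i\|=o(1)\|f\|$ to $\|f^-\|$. It follows that
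$$\|f\|=\E f+2\|f^-\|\le(1-\gamma)\E f+(\gamma c_k+o(1))\|f\|+2\|f^-1_H\|.$$
By \eqref{gc}, $(1-\gamma)\E f\ge-2\|f^-1_H\|$. This contradicts \eqref{sep}, because $\gamma<1/3$.
\end{proof}

Next we construct the local exchanges.

\begin{definition}
A {\em request} $r=(Z,R^+,R^-)$ consists of a set $Z$ of {\em root} vertices and two sets $R^\pm$ of lines inside $Z$, such that $R^+-R^-$ is divisible. We call $R^+-R^-$ its {\em value}. Given a sequence $Y$ of distinct vertices outside $Z$, a line is {\em new} if it is inside $Z\cup Y$ but not inside $Z$. A {\em gadget} for $r$ on $Y$ is a pair of matchings $P^\pm$ of allowed points inside $Z\cup Y$ such that
$$\partial P^+=R^++W\qquad\text{and}\qquad\partial P^-=R^-+W$$
for some set $W$ of new lines.
\end{definition}

The request $-r$ is obtained by exchanging $R^+$ and $R^-$. The sum of two requests is formed by taking unions, and is defined when their sets $R^+$ are disjoint and their sets $R^-$ are disjoint. We identify a point $x$ with the request $(x,\partial x,\emptyset)$.

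A {\em sample} of size $M$ is a sequence $Y$ with $M$ entries from each part. It is {\em good} for $Z$ if its entries are distinct and outside $Z$, and for each line $\ell$ inside $Z\cup Y$ at most $\gamma'M$ entries $u$ satisfy $\ell+u\in A$. By Chernoff's bound, a random sample fails to be good with probability at most $(|Z|+kM)^de^{-\Omega(M)}+o(1)$.

Let $Y$ be good for $Z$. The {\em root part} of a face is its intersection with $Z$. A {\em reduction} of $r$ to $Y$ is an integer combination of allowed points inside $Z\cup Y$ of the form
$$\Psi=\sum_{\ell\in R^+}(\ell+u^+_\ell)-\sum_{\ell\in R^-}(\ell+u^-_\ell)+\Psi',$$
where $u_\ell^\pm\in Y$, each point of $\Psi'$ has at least two vertices in $Y$, and the {\em remainder} $R^+-R^--\partial\Psi$ is supported inside $Y$. We say that $Y$ {\em solves} $r$ if it is good and some reduction has remainder zero.

Reductions always exist, by a signed version of the cover-down procedure of \cite{GKLO}. First choose the vertices $u_\ell^\pm$, which clears all lines inside $Z$. Then take the faces $\rho\subseteq Z$ with $d>|\rho|\ge1$ in order of decreasing size. The link at $\rho$ of the current remainder is divisible and supported inside $Y$. Since $\gamma'<2^{1-d}$, Property \ref{p:Q} shows that it equals $\partial\Phi$ for some $\Phi$ inside $Y$ with $\rho*\Phi$ supported on allowed points. Adding $\rho*\Phi$ clears the lines with root part $\rho$, and otherwise affects only lines with smaller root parts.

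The remainder of a reduction has a class in the group $Q$ of Property \ref{p:Q} for the subbox $Y$. If this class is zero, then we can add allowed points inside $Y$ to make the remainder zero. Since $|Q|\le2$ and reductions can be added, we obtain:
\begin{equation}\label{sum}
\text{if $Y$ is good for the roots of $r+r'$ and solves neither $r$ nor $r'$, it solves $r+r'$.}
\end{equation}

\begin{lemma}\label{l:gadget}
Suppose that a request with a bounded number of roots is solved by at least a tenth of the samples of some bounded size $M$. Then there is a set of sequences, of bounded length and of density bounded away from zero, on each of which the request has a gadget.
\end{lemma}

We call a request with this conclusion {\em flexible}. In our applications the bounds depend only on $d$, $\gamma$ and $\gamma'$.

\begin{proof}
The {\em pattern} of a sample records which points formed from its positions and from $Z$ are allowed. There are boundedly many patterns, so the solving samples of some one pattern have density $\beta=\Omega(1)$. Fix a reduction $\Psi$ with remainder zero for this pattern.

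Consider sequences in which each entry of a sample is replaced by $N$ distinct {\em copies}, such that every choice of one copy per entry gives a sample of this pattern. Applying Jensen's inequality to one entry at a time, as in \cite{Erd}, shows that they have density at least $\beta^{N^{kM}}-o(1)$. Fix such a sequence. Let $Y$ consist of the first copies, and let $\pi$ fix $Z$ and send each copy to the corresponding first copy. A point $x$ formed from roots and copies is allowed if and only if $\pi x$ is. The construction below depends only on the isomorphism type of the request and the pattern, so a bounded $N$ provides enough copies.

We build $P^\pm$ in levels $j=d,d-1,\dots,0$. At level $j$ we add allowed points with exactly $j$ roots, so that afterwards:
\begin{itemize}
\item[(i)] $P^+$ and $P^-$ are matchings;
\item[(ii)] $R^+-R^--\partial(P^+-P^-)$ vanishes on all lines with at least $j$ roots;
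\item[(iii)] $\pi(P^+-P^-)$ is the restriction of $\Psi$ to the points with at least $j$ roots.
\end{itemize}
At level $d$, for each $\ell\in R^\pm$ we put $\ell+u$ in $P^\pm$, where $u$ is an unused copy of $u^\pm_\ell$. No later point lies on a line inside $Z$, so after level $0$ we shall have a gadget.

Let $j<d$. Let $Y'$ consist of the first $N'\geq 1$ copies of every entry, where $N'$ is large enough to include all copies used so far. A {\em fresh} copy is one outside $Y'$ that has not been used before. We treat the faces $\rho\subseteq Z$ of size $j$ one at a time, working in the box of parts missed by $\rho$. There we call a point $x$ allowed if $\rho\cup x$ is allowed.

Let $J$ be the link at $\rho$ of the vector in (ii). Other faces of the same level do not affect it. It is divisible, is supported inside $Y'$, and has entries in $\{0,\pm1\}$. Let $\rho*\Psi^\rho$ be the restriction of $\Psi$ to the points with root part $\rho$. By (iii) for the previous level, $\pi J=\partial\Psi^\rho$.

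Express $J-\pi J$ by applying \eqref{contract} to one part at a time. As $Y'$ contains equally many copies of each entry, $A_{\rho+v}$ is $\gamma'$-bounded inside $Y'$ for each relevant $v\in Y'$. By Property \ref{p:Q}, we can choose each $v*\Phi^v$ to be supported on allowed points, and then so is $\pi(v)*\Phi^v$. Adding $\Psi^\rho$, we obtain a list $\Phi$ of signed allowed points inside $Y'$ with
$$\partial\Phi=J\qquad\text{and}\qquad\pi\Phi=\Psi^\rho .$$
We modify this list in two steps. Both preserve these equations and use only allowed points.

{\em Splitting.} Replace each term $\pm x$ by the terms of $\pm(x-[x,y])$, where $y$ consists of fresh copies of the vertices of $x$. Now each line not inside $Y'$ has on it either no term, or one term of each sign. The terms on a line $\ell$ inside $Y'$ have the form $\pm(\ell+u)$ with distinct $u\notin Y'$, and their signs sum to $J(\ell)$.

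{\em Elimination.} On each line $\ell$ inside $Y'$, pair terms of opposite signs, leaving $|J(\ell)|$ terms unpaired. Replace each pair $(\ell+u)-(\ell+u')$ by the terms of
$$(\ell+u)-(\ell+u')-[\ell+u,\ell'+u'],$$
where $\ell'$ consists of fresh copies of the vertices of $\ell$. The two original terms cancel here. So this removes them from $\ell$, while on each of their other lines they are replaced by one term of the same sign. Every further line involved meets $\ell'$ and receives one term of each sign.

For each resulting term $\pm x$, put $\rho\cup x$ in $P^\pm$. This gives (ii) and (iii) for $\rho$. To check (i), first take a line $\rho\cup\ell$ with $\ell$ inside $Y'$. It receives a point only if $J(\ell)\ne0$, and then it receives one point, in the matching that did not yet cover it. Every other line of an added point contains a copy that was fresh for $\rho$, and so was not covered before. If this line contains $\rho$, it receives one point of each sign. Otherwise it is $(\rho\setminus\{z\})\cup x$ for some $z\in\rho$, and it determines the term $x$. Thus (i) holds.
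\end{proof}

Some requests may fail to be flexible. The next lemma supplies points that correct this failure.

\begin{lemma}\label{l:token}
There is a set $T$ of $\Omega(n^k)$ points with the following properties.
\begin{itemize}
\item[(a)] If $r$ has at most $2k^2$ roots, $x\in T$, and $r-x$ is defined, then $r$ or $r-x$ is flexible.
\item[(b)] If $x,y\in T$ lie on no common line, then $x+y$ and $-x-y$ are flexible.
\item[(c)] There are $x^*\in T$ and matchings $P_*^\pm$ of bounded size with $\partial P_*^+=\partial P_*^-+\partial x^*$. Either both matchings consist of allowed points, or $P_*^+=\{x^*\}$, $P_*^-=\emptyset$ and $T$ is an even subset of $A$.
\end{itemize}
\end{lemma}
\begin{proof}
Choose a constant $M$ such that, whenever $|Z|\le3k^2$, a random sample of any fixed size at least $M$ is good for $Z$ with probability at least $0.99$. Call a request {\em hard} if less than a tenth of the samples of size $M$ solve it. Note that $r$ is hard if and only if $-r$ is.

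Suppose first that fewer than $n^k/(10M^k)$ points are hard. Let $Y$ be the union of independent random samples $Y^0,\dots,Y^t$ of size $M$, where $t$ is a constant with $M^k0.9^t<0.1$. With probability at least $0.8$, each point $x$ inside $Y^0$ is solved by one of $Y^1,\dots,Y^t$. In that case each such $\partial x$ has class zero in the group $Q$ of $Y$.

Let $r$ have at most $3k^2$ roots. With probability at least $0.98$, both $Y^0$ and $Y$ are good for its roots. A reduction of $r$ to $Y^0$ is then a reduction to $Y$, and its remainder is an integer combination of these vectors $\partial x$. So $Y$ solves $r$ with probability at least $0.7$. By Lemma \ref{l:gadget}, every such $r$ is flexible. We take $T=X$, any allowed point $x^*$, $P_*^+=\{x^*\}$ and $P_*^-=\emptyset$.

Otherwise, let $T$ be the set of hard points. By \eqref{sum}, a sum of two hard requests with at most $3k^2$ roots in total is not hard. Together with Lemma \ref{l:gadget}, this gives (a) and (b). If $T$ contains an allowed point, or if $T$ is an even subset of $A$, then (c) is immediate.

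In the remaining case, some $[x^*,y]$ has an odd number of terms in $T$, and we may assume $x^*\in T$. Regard the signed terms of $x^*-[x^*,y]$ as requests, and add those belonging to $T$ in pairs. All resulting requests are flexible. Their sets $R^+$ are pairwise disjoint, as are their sets $R^-$, and their values sum to $\partial x^*$. Choose gadgets for them on pairwise disjoint sequences outside $x^*\cup y$, and let $P_*^\pm$ be the unions of their matchings $P^\pm$.
\end{proof}

The next two lemmas do not involve $A$, and are proved by induction for all $d\ge0$. Say that a set $F$ of points {\em spans} a set $R$ of lines if every divisible $J$ supported in $R$ equals $\partial\Phi$ for some $\Phi\in\Z^F$ with $\|\Phi\|_\infty\le\Lambda\|J\|_\infty$.

\begin{lemma}\label{l:dense}
Let $s\le n$ be a power of $2$. In a box with parts of size $s$, the set of all lines is spanned by a set $F$ with at most $\Lambda$ points on each line.
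\end{lemma}
\begin{proof}
If $d=0$ or $s=1$, one point suffices. Otherwise identify each part with $\Z_s$, and put $h=\lceil e^{\sqrt{\log n}}\rceil$. We show how to move a nonzero divisible vector $J$ into a subbox of side $s/2$ while controlling its norm.

By Hoeffding's inequality, some multiset $S$ of $h$ elements of $\Z_s$ has all nontrivial character averages at most $h^{-1/3}$ in absolute value. Let $D$ be the diagonal matrix whose entry at a point $x$ is the proportion of elements of $S$ equal to $\sum x_i$. Put $B=\partial\partial^*/s$ and $B'=\partial D\partial^*$. Both have all diagonal entries equal to $1$. Between two directions of lines, $B'-B$ is a direct sum of blocks indexed by planes, and each block has spectral norm at most $h^{-1/3}$ by the choice of $S$. So $B'-B$ has spectral norm $O(h^{-1/3})$.

The matrix $\partial^*\partial/s=\sum_i\E_i$ is a sum of $k$ commuting projections. Hence $B$ has eigenvalues in $\{1,\dots,k\}$ on the real image of $\partial$, and this space is also invariant under $B'$. With $p(z)=\prod_{j=1}^k(1-z/j)$, it follows that $p(B')$ has spectral norm $O(h^{-1/3})$ on this space. There are at most $kn^d$ lines, so for some $t=O(\sqrt{\log n})$,
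$$\|p(B')^tJ\|_\infty\le2^{-k}\|J\|_\infty .$$
Write $1-p(z)^t=zq(z)$ and put $\Phi=D\partial^*q(B')J$. Then $J-\partial\Phi=p(B')^tJ$. As $B'$ is nonnegative with row sums $k$, we have $\|\Phi\|_\infty\le\Lambda\|J\|_\infty$. The support of $\Phi$ lies in a fixed set with at most $h$ points on each line. Rounding down its entries, we get a divisible vector $J'=J-\partial\lfloor\Phi\rfloor$ with $\|J'\|_\infty\le2^{-k}\|J\|_\infty+h$.

Let $\psi$ reduce each vertex modulo $s/2$, into $\{0,\dots,s/2-1\}$. Then
\begin{equation}\label{halve}
\|\psi J'\|_\infty\le2^d\|J'\|_\infty\le\tfrac12\|J\|_\infty+2^dh .
\end{equation}
Express $J'-\psi J'$ by $k$ applications of \eqref{contract}. Let $F'$ be the set given by induction in dimension $d-1$, and take $\Phi^v$ supported in the translate of $F'$ by $v$ in its first coordinate. The step for $V_i$ then uses a fixed set with at most $\Lambda$ points on each line. Indeed, a line meeting $V_i$ receives points from at most three values of $v$. A line missing $V_i$ is a point of the smaller-dimensional box, and it belongs to at most $\Lambda$ of the translates.

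Repeat the procedure with $\psi J'$ in the subbox of side $s/2$, and continue until the side is $1$. There are $O(\log n)$ rounds, and by \eqref{halve} the vector entering each round has norm at most $\|J\|_\infty+2^kh$. Let $F$ be the union of the sets used.
\end{proof}

\begin{lemma}\label{l:sparse}
For every $\eta\in(0,1)$ there is $\eta'>0$ such that the following holds. If at most $n^{1-\eta}$ lines of $R$ lie on each plane, then there is a random set $F$ of points such that:
\begin{itemize}
\item[(a)] $F$ always spans $R$, and has at most $\Lambda$ points on each line and $n^{1-\eta'}$ on each plane;
\item[(b)] $\Prob(x\in F)\le\Lambda/n$ for every point $x$, and $\Prob(x\in F)\le n^{-1-\eta'}$ if $x$ is on no line of $R$.
\end{itemize}
\end{lemma}
\begin{proof}
For $d=0$, take one uniformly random point, or no point if $R$ is empty. Let $d\ge1$, and let $\eta_1\le\eta/4$ be a value of $\eta'$ that works for $d-1$ and $\eta/2$. Put $\delta=\eta_1/(2k)$ and $\eta'=\delta/2$, and let $s$ be a power of $2$ with $n^{1-\delta}\le s<2n^{1-\delta}$. We use the following form of Chernoff's bound: a sum of independent variables in $[0,b]$ with mean at most $\mu$ is at most $(\mu+b)\log n$ with probability $1-n^{-\omega(1)}$. We call events of such probability {\em likely}.

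Set $R_0=R$. For $i=1,\dots,k$, choose a uniformly random $s$-set $B_i\subseteq V_i$ and a uniformly random map $\psi_i:V_i\to B_i$, extended by the identity on other parts. Let $R_i$ be the set of images of the lines of $R_{i-1}$. It is likely that all fibres have size at most $\Lambda n^\delta$, in which case each $R_i$ has at most $n^{1-\eta/2}$ lines on each plane. If this bound ever fails, we stop and take $F=\emptyset$. Since $n^{1-\eta/2}\le s$, it is also likely that each line has at most $\Lambda$ preimages in $R_{i-1}$.

Given $R_{i-1}$, choose by induction a set $F_{i,v}$ for its link at each $v\in V_i$. These choices are independent of one another and of $B_i$ and $\psi_i$. Let $F$ be the union of all sets $v*F_{i,v}$ and $\psi_i(v)*F_{i,v}$, together with a copy of the set from Lemma \ref{l:dense}, placed in $B_1\times\dots\times B_k$ by uniformly random bijections. Under the likely events above, \eqref{contract} moves any divisible $J$ supported in $R$ into this subbox, increasing its norm by a factor at most $\Lambda$. So $F$ spans $R$, provided that each point belongs to at most $\Lambda$ of the sets $F_{i,v}$. This will follow from the next estimate.

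Fix $i$ and condition on $R_{i-1}$. A line $y$ missing $V_i$ is a point of the box in which the links live. It lies on a line of $(R_{i-1})_v$ for at most $dn^{1-\eta/2}$ vertices $v$. By (b) in dimension $d-1$,
\begin{equation}\label{mean}
\sum_{v\in V_i}\Prob(y\in F_{i,v})\le\Lambda n^{-\eta/2}+n^{-\eta_1}\le2n^{-\eta_1}.
\end{equation}
It is therefore likely that each such $y$ belongs to at most $\Lambda$ sets $F_{i,v}$, and hence that step $i$ puts at most $\Lambda$ points on each line missing $V_i$. A plane missing $V_i$ receives at most $\Lambda$ points from each $v$. By \eqref{mean}, it is likely to receive at most $\Lambda n^{1-\eta_1}$ in all.

A plane containing $b\in V_i$ receives points only from $v=b$ and $v\in\psi_i^{-1}(b)$, so at most $\Lambda n^{1+\delta-\eta_1}$ points. A line containing $b$ has at most $\Lambda$ points of $b*F_{i,b}$ on it. Given $B_i$, the sets $\psi_i(v)*F_{i,v}$ contribute to this line independently. Each contributes at most $\Lambda$, and the total mean is at most $2n^{1-\eta_1}/s\le1$, so the total is likely to be at most $\Lambda$. Finally, the set from Lemma \ref{l:dense} has at most $\Lambda s$ points on each plane. Thus (a) is likely.

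For (b), fix $x$. By \eqref{mean}, it belongs to some $\psi_i(v)*F_{i,v}$ with probability $O(n^{-1-\eta_1})$. It belongs to the set from Lemma \ref{l:dense} with probability at most $\Lambda s^d/n^k\le\Lambda n^{-1-\delta}$. Given $R_{i-1}$, it belongs to $x_i*F_{i,x_i}$ with probability at most $\Lambda/n$, and at most $n^{-1-\eta_1}$ if it is on no line of $R_{i-1}$. A fixed line enters $R_j\setminus R_{j-1}$ with probability at most $n^{-\eta/2}$, since it has at most $n^{1-\eta/2}$ possible preimages. These estimates give (b) with room to spare. Conditioning on (a) multiplies them by $1+o(1)$.
\end{proof}

We shall place many small structures by a standard random greedy procedure. For a set $I$ of indices, write $Z_I=\bigcup_{j\in I}Z_j$, and define $Y_I$ likewise.

\begin{lemma}\label{l:embed}
Let $C\ge1$ and $0<\eta<1/2$ be constants, and let $U$ be an $n^{-\eta}$-sparse set of lines. For each $j\in[N]$, let $Z_j$ be a set of at most $C$ vertices, and let $\mathcal E_j$ be a set of sequences of length at most $C$ and density at least $\beta=n^{-\eta/(4C)}$. Let $\mathcal I$ be a family of nonempty subsets of $[N]$ of size at most $C$, including all singletons, with each index in at most $\Lambda$ members. Suppose that $(Z_I)_{I\in\mathcal I}$ is $n^{-\eta}$-sparse.

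Then there are $Y_j\in\mathcal E_j$, each with distinct entries outside $Z_j$, such that the sets of new lines of the pairs $(Z_j,Y_j)$ are disjoint from each other and from $U$, and $(Z_I\cup Y_I)_{I\in\mathcal I}$ is $n^{-\eta/2}$-sparse.
\end{lemma}
\begin{proof}
Choose the $Y_j$ in order, stopping if the sets $Z_i\cup Y_i$ obtained so far are not $n^{-\eta/2}$-sparse. Until then, each plane has $O(n^{1-\eta/2})$ lines on it that are in $U$ or inside one of these sets. A random sequence thus has probability $O(n^{-\eta/2})\le\beta/2$ of producing such a line as a new line, of repeating an entry, or of meeting $Z_j$. We choose $Y_j$ uniformly among the other members of $\mathcal E_j$. Given the past, each value has at most $2/\beta$ times its uniform probability.

Fix a face $\rho$ with $|\rho|<d$. Say that $I$ is {\em hit} if all $Y_j$ with $j\in I$ get chosen and $\rho\subseteq Z_I\cup Y_I$. Any pairwise disjoint members of $\mathcal I$ are all hit with probability at most the product of their numbers
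$$q_I=(2/\beta)^C(C^2/n)^{|\rho\setminus Z_I|}.$$
Grouping the terms according to $\rho\cap Z_I$ gives $\sum_Iq_I=O(n^{d-|\rho|-3\eta/4})$.

Greedily partition $\mathcal I$ into $\Lambda$ classes of pairwise disjoint sets, and let $t=\lceil n^{d-|\rho|-2\eta/3}\rceil$. The probability that $t$ members of a given class are hit is at most $(\sum q_I)^t/t!\le2^{-t}$. With high probability this happens for no class and no $\rho$. As $\Lambda t\le n^{d-|\rho|-\eta/2}$, the procedure then runs to the end and gives the required sparsity.
\end{proof}

Now fix $T$, $x^*$ and $P_*^\pm$ as in Lemma \ref{l:token}. We can assemble the absorber.

\begin{lemma}\label{l:absorb}
Let $R$ be a sparse set of lines disjoint from $\partial P_*^+$. There is a sparse divisible set $U$ of lines, disjoint from $R$, with the following property. For each divisible $J\subseteq R$, there is a matching $P$ with $\partial P=U+J$ and $P\cap A\subseteq P_*^+$.
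\end{lemma}
\begin{proof}
Take a set $F$, which we may assume nonempty, as in Lemma \ref{l:sparse}(a). For each $x\in F$ create $\Lambda$ positive and $\Lambda$ negative {\em terms} at $x$. Then every divisible $J\subseteq R$ is obtained by applying $\partial$ to the signed sum of some set of terms.

For a line $\ell$ and a vertex $u$ in the part it misses, put $a_u(\ell)=\partial(\ell+u)-\ell$. For each positive term $c$ at $x$ and each line $\ell\subseteq x$, let $a(c,\ell)=a_u(\ell)$. For each negative term $c$ at $x$ and each line $\ell\subseteq x$, let
$$b(c,\ell)=\sum_{\ell'\in a_u(\ell)}a_{u(\ell')}(\ell').$$
Here all the vertices $u$ and $u(\ell')$ used for $c$ are distinct entries of a sequence $Y_c$ outside $x$, to be chosen below. Both $a(c,\ell)+\ell$ and $b(c,\ell)-\ell$ are divisible. Let $r_1,\dots,r_N$ list the requests with the following pairs $(R^+,R^-)$:
\begin{itemize}
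\item[(1)] $(\emptyset,\sum_\ell a(c,\ell))$ for each positive term $c$, and $(\emptyset,\sum_\ell b(c,\ell))$ for each negative term $c$;
\item[(2)] $(a(c,\ell)+b(c',\ell),\emptyset)$ for each positive term $c$ and negative term $c'$ on a line $\ell$;
\item[(3)] $(a(c,\ell)+\ell,\emptyset)$ for each positive term $c$ on a line $\ell\in R$.
\end{itemize}
The roots of a request are the vertices of the points and sequences of its terms. There are at most $(k+1)^2\le2k^2$ of them. For each $j\in[N]$ we also need three points $x_j,y_j,z_j\in T$, with $z_N=x^*$.

Choose the sequences $Y_c$ and all these points other than $z_N$ by Lemma \ref{l:embed}, avoiding the lines of $R\cup\partial P_*^+$. A term at $x$ has root set $x$, and a point to be chosen from $T$ has empty root set. Besides the singletons, $\mathcal I$ has two members for each $j$. One consists of the terms of $r_j$ together with $x_j$. The other consists of $z_{j-1},x_j,y_j,z_j$, with $z_0$ and $z_N$ omitted. Each term occurs in at most $\Lambda$ requests, and a face inside the union of two collinear points is inside one of them. So the hypotheses follow from the sparsity of $F$.

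By Lemma \ref{l:token}(a), there is $e_j\in\{0,1\}$ such that $r_j-e_jx_j$ is flexible. Let $\mathcal R$ consist of the following requests, for $j\in[N]$:
$$r_j-e_jx_j,\qquad -y_j-z_j,\qquad\text{and the sums of two of } z_{j-1},x_j,y_j,$$
again omitting $z_0$. All are flexible, and their root sets form a sparse family. Their sets $R^-$ are disjoint from each other and from $R\cup\partial P_*^-$.

Apply Lemma \ref{l:embed} again, with singletons only, to choose a gadget $P_r^\pm$ for every $r\in\mathcal R$. This time we avoid $R$, $\partial P_*^+$ and all lines inside root sets. Then
$$U=\partial P_*^-+\sum_{r\in\mathcal R}\partial P_r^-$$
is a sparse divisible set of lines disjoint from $R$. To {\em switch} $r$ is to replace $P_r^-$ by $P_r^+$ in this sum, which adds the value of $r$.

Given $J$, select a set of terms representing it. On each line $\ell$, the selected positive terms outnumber the selected negative terms by $J(\ell)\in\{0,1\}$, so we can pair them with $J(\ell)$ positive terms left over. Take the requests (1) of the selected terms, the requests (2) of the pairs, and the requests (3) of the terms left over. Their values sum to $J$. Let $I$ be their set of indices, and switch $r_j-e_jx_j$ for all $j\in I$. This adds $J-\sum_je_j'\partial x_j$, where $e_j'=e_j$ for $j\in I$ and $e_j'=0$ otherwise.

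Let $h_j\in\{0,1\}$ be the parity of $e_1'+\dots+e_j'$, with $h_0=0$. Switch $-y_j-z_j$ whenever $h_j=1$. The total change is now
$$J-\sum_{j=1}^N\big(h_{j-1}\partial z_{j-1}+e_j'\partial x_j+h_j\partial y_j\big)-h_N\partial x^* .$$
Each bracket has zero or two nonzero terms, and in the latter case we cancel it by switching the corresponding sum. Finally, if $h_N=1$, replace $P_*^-$ by $P_*^+$. The points now in use form a set $P$ with $\partial P=U+J$, and all of them outside $P_*^+$ are allowed.
\end{proof}

The last ingredient is the following special case of a theorem of Ehard, Glock and Joos.

\begin{theorem}[{\cite[Theorem 1.2]{EGJ}}]\label{t:EGJ}
Let $k\ge2$ and $\varepsilon=1/(100k^2)$, and let $\Delta$ be large. Let $\mathcal H$ be a $k$-uniform hypergraph with degrees at most $\Delta$, codegrees at most $\Delta^{1/2}$, and at most $\exp(\Delta^{\varepsilon^2})$ edges. Suppose we are given at most $\exp(\Delta^{\varepsilon^2})$ sets of edges, each of size at least $\Delta^{3/2}$. Then some matching of $\mathcal H$ contains $(1\pm\Delta^{-\varepsilon})|E|/\Delta$ edges from each given set $E$.
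\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
We prove (b) first. Put $\eta=1/(200k^2)$ and $p=n^{-\eta/(5d^2)}$. Fix any Latin hypercube $L_0$, select each of its points independently with probability $p$, and let $R$ be the set of lines covered by the selected points. Then $R$ is divisible. With high probability it is sparse and disjoint from $\partial P_*^+$.

Each line $\ell$ has at least $n/2$ allowed points outside $L_0$ on it. The other lines through these points are covered by pairwise distinct points of $L_0$. By Chernoff's bound, we may therefore also assume that
\begin{equation}\label{reserve}
\text{on each line there are at least $p^dn/4$ allowed points whose other lines are all in $R$.}
\end{equation}
Take $U$ from Lemma \ref{l:absorb}, and let $w$ be given by Lemma \ref{l:frac} for $U\cup R$.

Form a hypergraph $\mathcal H$ on the lines outside $U\cup R$ by including each edge $\partial x$ independently with probability $nw(x)/3$. Its codegrees are at most $1$, and with high probability all its degrees are $n/3\pm n^{2/3}$. Apply Theorem \ref{t:EGJ} with $\Delta=n/3+n^{2/3}$, taking for each plane the set of edges that come from points on it. Suppose that $a$ lines outside $U\cup R$ lie on this plane in one of its two directions. Then $a\geq n/2$, and the set has at least $a(\Delta-2n^{2/3})$ edges. So the matching covers all but $O(n^{1-2\eta})$ of these $a$ lines. We obtain a matching of allowed points whose uncovered lines outside $U\cup R$ form an $n^{-\eta}$-sparse set.

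Apply Lemma \ref{l:embed} with $C=d$, with these uncovered lines as root sets, and with the one-vertex sequences given by \eqref{reserve}. This is possible because $p^d/4\ge n^{-\eta/(4d)}$. It extends the matching to a matching $P_1$ of allowed points that covers every line outside $U\cup R$ and no line of $U$.

The set $J=\one-U-\partial P_1$ is a divisible subset of $R$. Take $P$ from Lemma \ref{l:absorb}. Then $L=P\cup P_1$ is a Latin hypercube with $L\cap A\subseteq P_*^+$. If $L$ does not avoid $A$, then by Lemma \ref{l:token}(c) we have $L\cap A=\{x^*\}$, and $T$ is an even subset of $A$ containing $x^*$. Hence $|L\cap T|=1$, and $T$ is a parity obstruction. This proves (b).

For (a), Property \ref{p:example} gives an unavoidable $m$-array whenever $m>n/2^d$. Let $m\le n/2^d$, and suppose that an $m$-array is unavoidable. Since $2^{-d}<\gamma_d$, part (b) shows that it contains a parity obstruction $T$. By Property \ref{p:min}, $T$ is the blow-up of a Latin hypercube of order $2^d$, with classes of size $n/2^d$. Permuting the classes of one part cyclically gives a second Latin hypercube of order $2^d$, disjoint from the first. Replace each of its points by a Latin hypercube of order $n/2^d$. The result is a Latin hypercube of order $n$ disjoint from $T$, a contradiction.
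\end{proof}

\end{document}
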